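\documentclass[a4paper]{amsart}

\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}{Definition}

\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\newtheorem*{exmp}{Example}

\newcommand{\eps}{\varepsilon}
\newcommand{\IC}{\mathbb C}
\newcommand{\IP}{\mathbb P}
\newcommand{\HH}{\mathrm H}
\newcommand{\shO}{\mathcal O}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Chow}{Chow}

\numberwithin{equation}{section}

\begin{document}

\title[Seshadri constants and fibrations]
{Seshadri constants and almost holomorphic fibrations on projective
  manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We study the question of which geometry forces the Seshadri constant
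  $\eps$ of an ample line bundle $L$ at a very general point of a
  projective manifold $X$ to be small. On a surface of large degree,
  the cause is a fibration by curves of small degree
  (see~\cite{nakamaye03}). In higher dimensions, Hwang and Keum
  obtained in~\cite{hwang03} a rational map, whose fibres may meet each
  other.

  We prove that in every dimension $n$ there is an almost holomorphic
  fibration of $X$, possibly over a point, whose general fibre $F$ has
  dimension $k \geq 1$ and satisfies $\eps^k \leq L^k \cdot F \leq (n^3
  \eps)^{k!}$. So $\eps$ is bounded if and only if $X$ has an almost
  holomorphic fibration with fibres of bounded degree. No assumption is
  made on the canonical bundle.

  For Picard number one, we show that $L^n \leq (n \, L \cdot C)^n$ for
  every curve $C$ through a general point, which extends Nadel's bound
  (cf.~\cite{nadel91}) from rational curves to all curves, and that
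  $\eps$ grows at least like a power of $L^n$. For threefolds we get
  $\eps \geq \frac 1 3 (L^3)^{1/3}$, the analogue of Steffens' theorem
  on surfaces (cf.~\cite{steffens98}). As an application, canonically
  polarized $n$-folds of Picard number one that are covered by curves
  of bounded geometric genus form a bounded family.
\end{abstract}

\maketitle

\tableofcontents

\section{Some base loci}
\label{s:base}

Varieties are irreducible and, unless another field is mentioned,
defined over $\IC$. A \emph{projective manifold} is a smooth projective
variety. The order of a section of a line bundle at a smooth point is
its order of vanishing there; the zero section has order $\infty$. We
say that a rational map is \emph{regular along} a subset if it is
defined at every point of this subset.

The two lemmata of this section are forms of the differentiation and gap
arguments of Ein, K\"uchle and Lazarsfeld~\cite{ekl95}, which go back to
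the product theorems of Faltings~\cite{faltings91} and
Nadel~\cite{nadel91}. We include the proofs because we also need the
case of a point which moves only in a divisor.

Throughout this section, $Z$ is a projective variety, $M$ a line bundle
on $Z$, and $T$ a smooth affine locally closed subvariety of the smooth
locus $Z_\reg$. We set $\Delta := \{(t, t) : t \in T\} \subset Z \times
T$. An element $s \in \HH^0(Z, M) \otimes \shO(T)$ is viewed as a
section of the pull-back of $M$ to $Z \times T$, and $s_t \in \HH^0(Z,
M)$ denotes its restriction to $Z \times \{t\}$.

\begin{defn}
  For $j \geq 1$, let $H_j \subset \HH^0(Z, M) \otimes \shO(T)$ be the
  submodule of all sections that have order at least $j$ at every point
  of $\Delta$. Let $B_j \subset Z \times T$ be the set of their common
  zeros.
\end{defn}

So we have $\Delta \subset B_1 \subset B_2 \subset \cdots$, and $B_j
\neq Z \times T$ if $H_j \neq 0$.

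\begin{rmk}
  Using $z - t$ and $t$ as local coordinates, one sees that $s \in H_j$
  if and only if $s_t$ has order at least $j$ at $t$ for all $t \in T$.
  Thus $H_j$ is the kernel of the $\shO(T)$-linear map from $\HH^0(Z, M)
  \otimes \shO(T)$ to the sections over $T$ of the bundle of $(j -
  1)$-jets of $M$. In particular, $H_j \neq 0$ if for every $t \in T$
  some non-zero section of $M$ has order at least $j$ at $t$.
\end{rmk}

\begin{lem}
  \label{lem:diff}
  Let $V \subset B_j$ be a subvariety that dominates $Z$, and let $i
  \geq 0$. Then every $s \in H_{j + i}$ has order greater than $i$ at
  every point of $V \cap (Z_\reg \times T)$.
\end{lem}

\begin{proof}
  The order is upper semicontinuous on the smooth variety $Z_\reg \times
  T$, so it suffices to consider the order $e$ of $s$ at a general point
  $(z, t)$ of $V$. Suppose that $e \leq i$. Since $V$ dominates $Z$, the
  restriction of $s$ to $\{z\} \times T$ also has order $e$ at $t$
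  (lemma~2.1 of~\cite{ekl95}). As $T$ is smooth and affine, there is a
  differential operator $D$ of order at most $e$ on $T$ with $(Ds)(z, t)
  \neq 0$, where $D$ acts on the factor $\shO(T)$. But $D$ lowers orders
  by at most $e$, so $Ds \in H_j$. This contradicts $(z, t) \in B_j$.
\end{proof}

\begin{lem}
  \label{lem:gap}
  Let $V_0$ be an irreducible component of $B_j$ of codimension at most
  $c$ in $Z \times T$, and assume that $H_{j + ci} \neq 0$ for some $i
  \geq 1$. Then there are an integer $l$ with $j \leq l \leq j + (c - 1)
  i$ and a subvariety $V \supset V_0$ which is an irreducible component
  of both $B_l$ and $B_{l + i}$.
\end{lem}

\begin{proof}
  Choose a chain $V_0 \subset V_1 \subset \dots \subset V_c$ in which
  $V_\nu$ is an irreducible component of $B_{j + \nu i}$. The
  codimensions of these $c + 1$ varieties lie between $1$ and $c$, so
  two consecutive ones are equal.
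\end{proof}


\section{Subvarieties of small degree}

Nadel~\cite{nadel91}, Campana~\cite{campana91} and Koll\'ar, Miyaoka and
Mori~\cite{kmm92} bounded the degree of a Fano manifold of Picard number
one by the degree of a covering family of rational curves. The product
theorem which is used there applies to curves of any genus (see
also~\cite{tsuji99}), and for large degree it yields a rational map that
contracts the curves. To conclude, one has to know that the general
curve avoids the indeterminacy locus. This is automatic for free
rational curves, which can be moved off any subset of codimension two,
but it is not automatic for curves of higher genus.

In this section we construct a rational map for which it holds without
any deformation theory, and for subvarieties of any dimension.

\subsection{Curves}

\begin{prop}
  \label{prop:curves}
  Let $X$ be a projective manifold of dimension $n \geq 1$, $M$ a line
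  bundle on $X$ and $i \geq 1$ an integer with $h^0(X, M) > \binom{ni +
    n}{n}$. Then there are a dense open subset $U \subset X$ and a
  non-constant rational map $g$ from $X$ to a projective space with the
  following property. Let $C \subset X$ be an irreducible curve that
  meets $U$ and satisfies:
  \begin{equation}
    \label{equ:small}
    \text{a section of $M$ of order $> i$ at some point of $C$
      vanishes on $C$.}
  \end{equation}
  Then $g$ is regular along $C$ and constant on $C$.

  If $X$ and $M$ are defined over a subfield $E \subset \IC$, then $U$
  and $g$ can be chosen over $E$.
\end{prop}

\begin{proof}
  We use the notation of section~\ref{s:base} with $Z = X$ and with a
  dense affine open subset $T \subset X$. Having order $ni + 1$ at a
  given point imposes at most $\binom{ni + n}{n}$ conditions, so $H_{ni
    + 1} \neq 0$. We apply lemma~\ref{lem:gap} with $j = 1$ and $c = n$
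  to a component of $B_1$ that contains $\Delta$. This gives an integer
  $l$ such that $B := B_{l + i}$ has an irreducible component which
  contains $\Delta$ and lies in $B_l$. Its dimension is $n + r$ with $0
  \leq r < n$.

  Let $V \subset X \times X$ be the closure of the union of \emph{all}
  components of $B$ of dimension $n + r$ which contain $\Delta$ and lie
  in $B_l$. Let $W \subset X \times X$ be the union of $X \times (X
  \setminus T)$ and of the closures of the other components of $B$. For
  $z \in X$, we write $V_z := \{t \in X : (z, t) \in V\}$, and we define
  $W_z$ in the same way.

  Every component of $V$ dominates the first factor, and none of them is
  contained in $W$. Hence there is a dense open subset $U \subset X$
  over which $V$ is flat with reduced fibres of pure dimension $r$, and
  such that no component of $V_x$ lies in $W_x$ for $x \in U$. Fix a
  projective embedding of $X$, let $\delta$ be the degree of these
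  fibres, and let $\Chow$ be the projective algebraic set of effective
  $r$-cycles of degree $\delta$ on $X$. We define
  \begin{equation*}
    g: U \to \Chow, \quad x \mapsto [V_x].
  \end{equation*}
  This map is not constant because $x \in V_x \neq X$ for all $x \in U$.
  If $X$ and $M$ are defined over $E$, we choose $T$ and the embedding
  over $E$. Then the sets $B_j$ are defined over $E$, and so are $V$ and
  $W$, as their definitions are invariant under conjugation. So we can
  take $U$ and $g$ over $E$.

  Now let $C$ be a curve as in the statement, and fix $x \in C \cap U$.
  We claim that
  \begin{equation}
    \label{equ:trapped}
    V_z \subset V_x \cup W_x \quad \text{for all $z \in C$.}
  \end{equation}
  Let $t \in V_z$. If $t \notin T$, then $t \in W_x$. If $t \in T$, then
  every $s \in H_{l + i}$ has order greater than $i$ at $(z, t)$ by
  lemma~\ref{lem:diff}. (Here we use that $X$ is smooth at $z$.) Thus
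  $s_t$ has order greater than $i$ at $z$, and $s_t(x) = 0$
  by~\eqref{equ:small}. This means $(x, t) \in B \subset V \cup W$,
  which proves~\eqref{equ:trapped}.

  Let $\mathcal S \subset \Chow$ be the set of cycles with support in
  $V_x \cup W_x$, and let $A_1, \dots, A_p$ be the components of $V_x$.
  Every cycle in $\mathcal S$ can be written uniquely as $\sum a_\nu
  A_\nu + \eta$ with integers $a_\nu \geq 0$ and an effective cycle
  $\eta$ supported in $W_x$. The cycles with a given vector $a = (a_1,
  \dots, a_p)$ form a closed subset $\mathcal S_a$, being the image of a
  Chow variety of $W_x$. So $\mathcal S$ is the disjoint union of
  finitely many closed subsets $\mathcal S_a$. For $a = (1, \dots, 1)$,
  the cycle $\eta$ has degree zero. Therefore $g(x)$ is an isolated
  point of $\mathcal S$.

  Finally, let $X' \subset X \times \Chow$ be the closure of the graph
  of $g$, and let $\pi: X' \to X$ be the projection. If $(z, \zeta) \in
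  X'$, then $\zeta$ is a limit of cycles $[V_{x'}]$ with $x' \to z$, so
  it is supported in $V_z$. By~\eqref{equ:trapped}, we get $\pi^{-1}(C)
  \subset C \times \mathcal S$. As $\pi$ is proper and birational and
  $X$ is normal, the fibres of $\pi$ are connected, and so is
  $\pi^{-1}(C)$. This set contains $(x, g(x))$. Hence
  \begin{equation*}
    \pi^{-1}(C) = C \times \{g(x)\}.
  \end{equation*}
  By Zariski's main theorem, $\pi$ is an isomorphism over a
  neighbourhood of $C$. So $g$ is regular along $C$ with constant value
  $g(x)$.
\end{proof}

\subsection{Subvarieties of arbitrary dimension}

\begin{thm}
  \label{thm:contract}
  Let $X$ be a projective manifold of dimension $n \geq 1$ and $L$ a nef
  and big line bundle on $X$, both defined over a subfield $E \subset
  \IC$. There are a dense open subset $U \subset X$ and a non-constant
  rational map $g$ from $X$ to a projective space, both defined over
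  $E$, with the following property. Let $Y \subset X$ be a subvariety of
  dimension $k \geq 1$ that meets $U$, such that $L|_Y$ is ample and
  \begin{equation}
    \label{equ:degree}
    \left(n \, k^{k - 1} \, L^k \cdot Y\right)^n < L^n.
  \end{equation}
  Then $g$ is regular along $Y$ and constant on $Y$.
\end{thm}

We will apply proposition~\ref{prop:curves} to a complete intersection
curve in $Y$. Such a curve meets every divisor of $Y$, so we first have
to bound the orders of sections at general points of divisors.

\begin{lem}
  \label{lem:codim}
  Let $Z$ be a normal projective variety of dimension $k \geq 2$, $L$ an
  ample line bundle on $Z$, and $d := L^k$. Let $m$ and $N$ be positive
  integers with $N > m \, k^{k - 1} d$. Then the closed subset $\Sigma
  \subset Z_\reg$ of all points at which some non-zero section of $mL$
  has order at least $N$ is of codimension at least two.
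\end{lem}

\begin{proof}
  Suppose that $\Sigma$ contains $\Gamma \cap Z_\reg$ for a prime
  divisor $\Gamma$. We use the notation of section~\ref{s:base} with $M
  = mL$ and with a smooth dense affine open subset $T \subset \Gamma
  \cap Z_\reg$. Then $H_N \neq 0$.

  Let $w \in T$ be a very general point. Every component of $B_m$ that
  passes through $(w, w)$ contains $\Delta$. Furthermore, theorem~1
  of~\cite{ekl95}, applied to $\Gamma$, says that
  \begin{equation}
    \label{equ:ongamma}
    L \cdot C \geq \frac{\mult_w C}{k - 1}
  \end{equation}
  for every irreducible curve $C \subset \Gamma$ through $w$.

  We claim that there is an irreducible curve $C \subset Z$ through $w$
  with $L \cdot C < \frac 1 k \mult_w C$. Otherwise, $L - \frac 1 k P$
  would be nef on the blow-up of $Z$ at $w$, where $P$ is the
  exceptional divisor. As $mL - NP$ is effective, this would give
  \begin{equation*}
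    0 \leq \left(L - \tfrac 1 k P\right)^{k - 1} \cdot (mL - NP)
    = md - \frac N{k^{k - 1}} < 0.
  \end{equation*}

  Let $C$ be such a curve. By~\eqref{equ:ongamma}, it is not contained
  in $\Gamma$. A section of $mL$ of order at least $m$ at $w$ vanishes
  on $C$, so $C \times \{w\}$ lies in a component $V_0$ of $B_m$, and
  $V_0$ contains $\Delta$. The closure of the image of $V_0$ in $Z$ is
  irreducible and contains $\Gamma$ and $C$. Thus $V_0$ dominates $Z$.
  In particular, its codimension in $Z \times T$ is at most $k - 1$.

  Since $m + (k - 1) md \leq kmd \leq N$, lemma~\ref{lem:gap} applies
  with $j = m$, $c = k - 1$ and $i = md$. We obtain a common component
  $V \supset V_0$ of $B_l$ and of $B_{l + md} \neq Z \times T$. It
  dominates both $Z$ and $T$. Let $(z, t)$ be a general point of $V$,
  and let $A \subset Z$ be a component through $z$ of the fibre of $V$
  over $t$. Then $A$ has some codimension $e \geq 1$, it meets $Z_\reg$,
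  and it is an irreducible component of the base locus of the linear
  system $\{s_t : s \in H_{l + md}\}$. By lemma~\ref{lem:diff}, all
  members of this system have multiplicity greater than $md$ along $A$.

  We intersect $e$ general members one after the other, keeping at each
  step only the components that contain $A$. Since $A$ is a component of
  the base locus, all these intersections are proper, and since $L$ is
  ample, the resulting cycle has $L$-degree at most $m^e d$. It contains
  $A$ with multiplicity greater than $(md)^e$ (corollary~12.4
  of~\cite{fulton98}). As $L^{k - e} \cdot A \geq 1$, we get $d^e < d$,
  which is absurd.
\end{proof}

\begin{proof}[Proof of the theorem]
  Let $a$ be the largest non-negative integer with $(na)^n < L^n$.
  Condition~\eqref{equ:degree} says that $k^{k - 1} L^k \cdot Y \leq a$,
  so we can assume that $a \geq 1$. As $L$ is nef and big, $h^0(X, mL)$
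  is asymptotic to $m^n L^n / n!$. Hence $h^0(X, mL) > \binom{nma +
    n}{n}$ for large $m$. We fix such an $m$ and take $U$ and $g$ from
  proposition~\ref{prop:curves} with $M = mL$ and $i = ma$.

  If $Y$ is a curve, then $M \cdot Y \leq i$. So $Y$
  satisfies~\eqref{equ:small}, and we are done.

  Let $k \geq 2$, and let $\nu: Z \to Y$ be the normalization. We apply
  lemma~\ref{lem:codim} to $\nu^* L$ with $N = i + 1$. A general
  complete intersection curve $C' \subset Z$ of very ample divisors lies
  in $Z_\reg \setminus \Sigma$ and meets $\nu^{-1}(U)$. Set $C :=
  \nu(C')$. If a section $\sigma$ of $M$ has order greater than $i$ at a
  point of $C$, then $\nu^* \sigma$ has order at least $N$ at a point of
  $C'$, and so $\nu^* \sigma = 0$. Thus $C$ satisfies~\eqref{equ:small},
  and $g$ is regular along $C$ and maps it to a point.

  Choose a hyperplane that does not contain this point, and let $D$ be
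  the corresponding member of the linear system without fixed components
  that defines $g$. Then $D \cap C = \emptyset$. So $\nu^* D$ is an
  effective Cartier divisor with $\nu^* D \cdot C' = 0$, which implies
  $\nu^* D = 0$, i.e.\ $D \cap Y = \emptyset$. On $X \setminus D$, the
  map $g$ is a morphism to an affine space. Hence it is regular along
  $Y$ and constant on $Y$.
\end{proof}


\section{The Seshadri constant in terms of fibrations}

In this section, $X$ is a projective manifold of dimension $n \geq 1$
and $L$ an ample line bundle on $X$.

\subsection{Basic facts}

\begin{defn}
  The \emph{Seshadri constant} of $L$ at $x \in X$ is
  \begin{equation*}
    \eps(L; x) := \inf_{C \ni x} \frac{L \cdot C}{\mult_x C},
  \end{equation*}
  where $C$ runs through the irreducible curves containing $x$. It takes
  the same value at all very general points. We denote this value by
  $\eps(L)$.
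\end{defn}

We refer to chapter~5 of~\cite{lazarsfeld04} for the general theory.
Every subvariety $Y$ of dimension $k \geq 1$ through a very general
point satisfies
\begin{equation}
  \label{equ:trivial}
  \eps(L)^k \leq L^k \cdot Y.
\end{equation}
The following converse is due to Ein, K\"uchle and Lazarsfeld.

\begin{prop}
  \label{prop:ekl}
  Let $\mathcal B \subset X$ be a countable union of proper closed
  subvarieties. Then there is a subvariety $Y \not\subset \mathcal B$ of
  some dimension $k \geq 1$ with $L^k \cdot Y \leq (k \, \eps(L))^k$.
\end{prop}

\begin{proof}
  Theorem~3.1 of~\cite{ekl95} states that $\eps(L) \geq \alpha$ if $L^k
  \cdot Y \geq (k \alpha)^k$ for all subvarieties $Y \not\subset
  \mathcal B$ of all dimensions $k \geq 1$. So for every $\alpha >
  \eps(L)$, some $Y \not\subset \mathcal B$ has $L^k \cdot Y < (k
  \alpha)^k$. Since $L^k \cdot Y$ is an integer, it suffices to take
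  $\alpha$ close to $\eps(L)$.
\end{proof}

\begin{defn}
  An \emph{almost holomorphic fibration} of $X$ is a dominant rational
  map $f: X \dashrightarrow S$ with $\dim S < n$ which restricts to a
  proper morphism with connected fibres from a dense open subset of $X$
  onto a dense open subset of $S$. We allow $S$ to be a point.
\end{defn}

The general fibres of such a map are pairwise disjoint projective
manifolds with trivial normal bundle.

\subsection{The fibration theorem}

On a surface, $\eps(L)$ can only be much smaller than $\sqrt{L^2}$ if
there is a morphism onto a curve with fibres of small degree. This was
shown by Nakamaye~\cite{nakamaye03} and by Hwang and
Keum~\cite{hwang03}. Ambro and Ito (see the introduction
of~\cite{ambro20}) point to the problem of understanding the
corresponding phenomenon in any dimension. Hwang and Keum proved that
$X$ then carries a non-trivial rational fibration whose fibres contain
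the curves responsible for the small Seshadri constant. In a Calabi-Yau
setting, a rational fibration whose fibres are not of general type is
obtained in~\cite{uniform26}.

Every variety of dimension at least two has many rational fibrations,
whereas the existence of a non-constant almost holomorphic one is a
strong restriction. Our main result shows that the almost holomorphic
fibrations alone decide whether $\eps(L)$ is bounded.

\begin{thm}
  \label{thm:main}
  Let $X$ be a projective manifold of dimension $n \geq 1$ and $L$ an
  ample line bundle on $X$. There is an almost holomorphic fibration of
  $X$ whose general fibre $F$, of dimension $k$ say, satisfies
  \begin{equation}
    \label{equ:main}
    \eps(L)^k \leq L^k \cdot F \leq \left(n^3 \, \eps(L)\right)^{k!}.
  \end{equation}
  The first inequality holds for every almost holomorphic fibration of
  $X$.
\end{thm}

We will start with the subvariety of proposition~\ref{prop:ekl} and
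enlarge it until it becomes a fibre. One such step is carried out in the
next lemma.

Fix a countable algebraically closed subfield $E_0 \subset \IC$ over
which $X$ and $L$ are defined. Let $\mathcal B$ be the union of all
proper closed subvarieties of $X$ that are defined over $E_0$.

\begin{lem}
  \label{lem:step}
  Let $x \in X \setminus \mathcal B$, and let $Y \subset X$ be a
  subvariety of dimension $k \geq 1$ through $x$. Then there is a
  subvariety $G \supset Y$, of dimension $r$ say, such that
  \begin{equation}
    \label{equ:step}
    L^r \cdot G \leq \left(r \, k^{k - 1} \, L^k \cdot Y\right)^r,
  \end{equation}
  and such that either $r > k$, or $Y$ is a general fibre of an almost
  holomorphic fibration of $X$.
\end{lem}

\begin{proof}
  Let $E \subset E_0(X)$ be the ring of all rational functions over
  $E_0$ that are regular along $Y$. Every $\varphi \in E$ is constant on
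  $Y$. If $\varphi \neq 0$, then $\varphi(x) \neq 0$ because $x \notin
  \mathcal B$, and so $1 / \varphi \in E$. Thus $E$ is a field, which we
  embed into $\IC$ by evaluation at $x$. It is algebraically closed in
  $E_0(X)$ since the local rings of $X$ are normal.

  Choose a smooth affine variety $S$ over $E_0$ with function field $E$.
  Let $f: X \dashrightarrow S$ be the induced rational map and $X^\circ$
  its domain of definition. The generic fibre $X^\circ_\eta$ of $X^\circ
  \to S$ over $E_0$ is a smooth and geometrically integral variety over
  $E$ with function field $E_0(X)$. Its base change to $\IC$ is the
  fibre $X^\circ_s$ over $s := f(x)$. By the definition of $E$, we have
  $Y \subset X^\circ_s$. Let $G$ be the closure of $X^\circ_s$ in $X$.

  If $r = k$, then $X^\circ_s = Y$ is projective. So $X^\circ_\eta$ is
  proper, and $X^\circ \to S$ is smooth and proper with connected fibres
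  over a dense open subset defined over $E_0$, which necessarily
  contains $s$. Hence $f$ is an almost holomorphic fibration with
  general fibre $Y$.

  It remains to prove~\eqref{equ:step}. Let $G' \to G$ be a projective
  resolution of singularities which is defined over $E$ and which is an
  isomorphism over $X^\circ_s$. We view $Y$ as a subvariety of $G'$. The
  pull-back of $L$ to $G'$ is nef and big of degree $L^r \cdot G$, and
  it is ample on $Y$. The point $x$ corresponds to an embedding of
  $E(G') = E_0(X)$ into $\IC$, so it lies in every dense open subset of
  $G'$ that is defined over $E$.

  Suppose that~\eqref{equ:step} fails. Then theorem~\ref{thm:contract},
  applied to $G'$, gives a non-constant rational map over $E$ which is
  regular along $Y$ and constant on $Y$. A suitable quotient of two of
  its coordinates is a function $\varphi \in E_0(X) \setminus E$ which,
  as a function on $X^\circ_s$, is regular along $Y$.

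  Let $D$ be a component of the polar divisor of $\varphi$ on $X^\circ$.
  It is defined over $E_0$. If $D$ does not dominate $S$, it does not
  meet $X^\circ_s$. If $D$ dominates $S$, then $D_\eta$ is a pole of
  $\varphi$ on $X^\circ_\eta$, and so $D \cap X^\circ_s$ lies in the
  polar divisor of $\varphi$ on $X^\circ_s$. In both cases, $D \cap Y =
  \emptyset$. Hence $\varphi$ is regular along $Y$ also as a function on
  $X$, i.e.\ $\varphi \in E$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of the theorem]
  The first inequality of~\eqref{equ:main} is a special case
  of~\eqref{equ:trivial}.

  Write $\eps := \eps(L)$. Let $Y_0$ be a subvariety as in
  proposition~\ref{prop:ekl}, and choose $x \in Y_0 \setminus \mathcal
  B$. Applying lemma~\ref{lem:step} repeatedly, we get a chain $Y_0
  \subsetneq Y_1 \subsetneq \dots \subsetneq Y_p = F$ which ends with a
  general fibre of an almost holomorphic fibration. Set $k_\nu := \dim
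  Y_\nu$ and $\delta_\nu := (L^{k_\nu} \cdot Y_\nu)^{1 / k_\nu}$. Then
  \begin{equation*}
    1 \leq \delta_0 \leq k_0 \, \eps \quad \text{and} \quad
    \delta_{\nu + 1} \leq n \, k_\nu^{k_\nu - 1} \, \delta_\nu^{k_\nu}.
  \end{equation*}
  If $p = 0$, we are done. If $p \geq 1$ and $k_0 = 1$, then $\delta_1
  \leq n \eps$, and we drop $Y_0$ from the chain. So we can assume that
  $k_0 \geq 2$ and $1 \leq \delta_0 \leq n \eps$. As $k_\nu \geq 2$, we
  have
  \begin{equation*}
    n^2 \delta_{\nu + 1} \leq n^{k_\nu + 2} \, \delta_\nu^{k_\nu}
    \leq \left(n^2 \delta_\nu\right)^{k_\nu}.
  \end{equation*}
  With $k = k_p$, this yields
  \begin{equation*}
    L^k \cdot F \leq \left(n^2 \delta_p\right)^{k_p}
    \leq \left(n^2 \delta_0\right)^{k_0 k_1 \cdots k_p}
    \leq \left(n^3 \eps\right)^{k!}. \qedhere
  \end{equation*}
\end{proof}

\begin{exmp}
  The smoothness of $X$ cannot be omitted. Let $X$ be the cone over the
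  rational normal curve of degree $e$, and let $L$ be the hyperplane
  bundle. Then $L^2 = e$ and $\eps(L) = 1$. Any two curves on $X$ meet,
  so the only almost holomorphic fibration is the constant map.
\end{exmp}


\section{Manifolds of Picard number one}

Steffens proved in~\cite{steffens98} that $\eps(L) \geq \lfloor
\sqrt{L^2} \rfloor$ for the ample generator $L$ on a surface of Picard
number one. His argument rests on the fact that curves on a surface are
divisors. The general lower bounds in dimension $n$, namely $1 / n$
in~\cite{ekl95} and its improvements in~\cite{nakamaye05}
and~\cite{ballay22}, are smaller than one and do not grow with $L^n$.

\begin{thm}
  \label{thm:rankone}
  Let $X$ be a projective manifold of dimension $n$ and Picard number
  one, and let $L$ be an ample line bundle on $X$.
  \begin{enumerate}
  \item There is a dense open subset $U \subset X$ such that
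    \begin{equation}
      \label{equ:rankone}
      L^n \leq \left(n \, k^{k - 1} \, L^k \cdot Y\right)^n
    \end{equation}
    for every subvariety $Y$ of dimension $k \geq 1$ that meets $U$. In
    particular, $L^n \leq (n \, L \cdot C)^n$ for every curve $C$ that
    meets $U$.
  \item If $n \geq 3$ and $N := n (n - 2)$, then
    \begin{equation}
      \label{equ:power}
      \eps(L) \geq \frac 1 N \left(L^n\right)^{1 / N}.
    \end{equation}
  \end{enumerate}
\end{thm}

\begin{proof}
  Take $U$ and $g$ from theorem~\ref{thm:contract}. If $Y$
  violated~\eqref{equ:rankone}, a general member of the linear system
  defining $g$ would be disjoint from $Y$. But this member is a non-zero
  effective divisor, hence ample. This proves (1).

  For (2), we can assume that $L$ generates the N\'eron-Severi group
  modulo torsion, because $\eps(aL) = a \, \eps(L)$ and $n \leq N$.
  Proposition~\ref{prop:ekl} gives a subvariety $Y$ of dimension $k \geq
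  1$ which meets $U$ and satisfies $L^k \cdot Y \leq (k \, \eps(L))^k$.

  If $k \geq n - 1$, then $Y$ is either $X$ or a divisor numerically
  equivalent to a positive integral multiple of $L$. So $L^n \leq L^k
  \cdot Y$, and $\eps(L) \geq \frac 1 k (L^n)^{1 / k}$ with $k \leq N$.

  If $k \leq n - 2$, then~\eqref{equ:rankone} gives
  \begin{equation*}
    \left(L^n\right)^{1 / n} \leq n \, k^{k - 1} \, (k \, \eps(L))^k
    \leq (nk \, \eps(L))^k.
  \end{equation*}
  So $\eps(L) \geq \frac 1{nk} (L^n)^{1 / (nk)}$ with $nk \leq N$. Since
  $L^n \geq 1$, we obtain~\eqref{equ:power} in both cases.
\end{proof}

For $n = 3$ we have $N = 3$. Together with~\eqref{equ:trivial}, this
determines the Seshadri constant up to a factor of three.

\begin{cor}
  \label{cor:threefold}
  For every ample line bundle $L$ on a smooth projective threefold of
  Picard number one,
  \begin{equation*}
    \frac 1 3 \sqrt[3]{L^3} \leq \eps(L) \leq \sqrt[3]{L^3}.
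  \end{equation*}
\end{cor}


\section{Adjoint bundles and curves of bounded genus}

If $\eps(L) > 2n$, then the linear system $|K_X + L|$ maps $X$
birationally onto its image (proposition~5.1.19
of~\cite{lazarsfeld04}). So theorem~\ref{thm:main} and
corollary~\ref{cor:threefold} give a statement of Reider type at general
points.

\begin{cor}
  Let $L$ be an ample line bundle on a projective manifold $X$ of
  dimension $n$. If $|K_X + L|$ does not define a birational map, then
  $X$ has an almost holomorphic fibration whose general fibre has
  $L$-degree at most $(2 n^4)^{n!}$. If, in addition, $X$ is a threefold
  of Picard number one, then $L^3 \leq 18^3$.
\end{cor}

The second application is a counterpart for varieties of general type of
the boundedness of Fano manifolds of Picard number one.

\begin{cor}
  \label{cor:genus}
  Let $X$ be a projective manifold of dimension $n$ with $K_X$ ample.
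  Assume that a curve of geometric genus at most $\gamma$ passes through
  a very general point of $X$. Then $X$ has an almost holomorphic
  fibration whose general fibre $F$, of dimension $k$ say, satisfies
  \begin{equation*}
    K_F^k \leq \left(2 n^3 (\gamma - 1)\right)^{k!}.
  \end{equation*}
  If $X$ has Picard number one, then
  \begin{equation}
    \label{equ:genus}
    K_X^n \leq \left(2n (\gamma - 1)\right)^n.
  \end{equation}
  For fixed $n$ and $\gamma$, those $X$ which have no non-constant
  almost holomorphic fibration, in particular those of Picard number
  one, form a bounded family.
\end{cor}

\begin{proof}
  There are a smooth family $\mathcal C$ of projective curves of genus
  at most $\gamma$ over a smooth base of dimension $n - 1$ and a
  dominant morphism $\mu: \mathcal C \to X$. As $K_{\mathcal C} - \mu^*
  K_X$ is effective, the image $C$ of a general member satisfies $K_X
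  \cdot C \leq 2 \gamma - 2$. In particular, $\eps(K_X) \leq 2 \gamma -
  2$. Since $K_F = K_X|_F$, the two inequalities follow from
  theorem~\ref{thm:main} and theorem~\ref{thm:rankone}. Finally,
  canonically polarized manifolds of given dimension and bounded volume
  form a bounded family by~\cite{kollar83}.
\end{proof}

\begin{exmp}
  Let $n \geq 3$, and let $X$ be the double cover of $\IP^n$ branched
  along a smooth hypersurface of degree $2 \gamma + 2$, where $\gamma >
  n$. Then $X$ has Picard number one, the preimage of a general line has
  genus $\gamma$, and $K_X^n = 2 (\gamma - n)^n$. So the exponent
  in~\eqref{equ:genus} cannot be improved.
\end{exmp}

The exponent in corollary~\ref{cor:threefold} is optimal as well. We do
not claim this for the exponent $k!$ in theorem~\ref{thm:main}, nor for
the exponent in~\eqref{equ:power} when $n \geq 4$. The loss occurs in
lemma~\ref{lem:codim}, whose bound is linear in $L^k$ rather than in
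$(L^k)^{1 / k}$. In particular, we have not proved an inequality
$\eps(L) \geq c_n (L^n)^{1 / n}$ for manifolds of Picard number one and
dimension $n \geq 4$.


\end{document}
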